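\documentclass[10pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec}
\usepackage[hidelinks]{hyperref}
\titleformat{\subsection}{\normalfont\itshape}{\thesubsection.\enspace}{1pt}{}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dt}{\frac{\mathrm d}{\mathrm dt}}
\DeclareMathOperator{\osc}{osc}
\newcommand{\proofstep}[1]{\par\smallskip\noindent\textbf{#1}\par\nobreak}
\allowdisplaybreaks[2]
\title{A Height Criterion for Wave Breaking in the Whitham Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
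\hrule

\begin{abstract}
The Whitham equation was proposed to capture two features of water waves
that the Korteweg--de Vries equation misses: steady waves have a greatest
height, and unsteady waves can break. Ehrnstr\"om and Wahl\'en \cite{EW}
constructed the highest steady wave, and Hur \cite{Hur} proved that
sufficiently steep waves break. The known breaking criteria start from a
large negative slope, and they leave open whether a wave must break merely
because it is high. We prove that it must. There is an absolute constant
$A$ such that, for every $u_0\in H^s(\R)$ with $s>3/2$,
$$\Bigl|\int_\R u_0^3\dd x\Bigr|>A\int_\R u_0^2\dd x
\quad\Longrightarrow\quad T^*<\infty .$$
Nothing is assumed about the slope, the width or the shape of the wave.
In the same way, every bore whose jump exceeds $A$ breaks, and for each
period every periodic wave of sufficiently large height breaks. The proof
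shares one idea with a method of Luo, Ye and Yin \cite{LYY} for the Degasperis--Procesi
equation. It rests on a modulus of continuity that is shared by all
unbroken solutions and does not depend on their data.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The equation and earlier results}

This paper concerns the Whitham equation
\begin{equation}\label{eq:W}
\begin{cases}
u_t+uu_x+K*u_x=0,&t>0,\ x\in\R,\\
u(0,x)=u_0(x),&x\in\R,
\end{cases}
\end{equation}
whose kernel is determined by
\begin{equation}\label{eq:symbol}
\widehat K(\xi)=\int_\R e^{-ix\xi}K(x)\dd x=\sqrt{\frac{\tanh\xi}{\xi}}.
\end{equation}
Gravity and the undisturbed depth are normalized to one, and $\frac23u$ is
the elevation of the surface. A datum $u_0\in H^s(\R)$, $s>3/2$, generates
a maximal strong solution
\[
u\in C([0,T^*);H^s(\R))\cap C^1([0,T^*);H^{s-1}(\R)).
\]
We say that this solution \emph{breaks} if
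\begin{equation}\label{eq:breaking}
T^*<\infty,\qquad \sup_{0\le t<T^*}\|u(t)\|_\infty<\infty,\qquad
\limsup_{t\uparrow T^*}\|u_x(t)\|_\infty=\infty.
\end{equation}

In the dispersionless shallow-water theory every localized wave breaks,
and in the Korteweg--de Vries theory none does. Water behaves in neither
way. Low waves propagate and weak bores are undular, while high waves and
strong bores break. Whitham \cite{Whitham1967}, \cite[Chapter~13]{Whitham1974}
introduced \eqref{eq:W}, which keeps the exact linear phase speed of gravity
waves, in search of a model that admits permanent waves as well as peaking
and breaking. Numerical studies of this and related equations include
\cite{FW,KLPS}.

For steady waves the role of the height is well understood. Ehrnstr\"om,
Groves and Wahl\'en \cite{EGW} constructed small solitary waves.
Ehrnstr\"om and Wahl\'en \cite{EW} proved Whitham's conjecture that the
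branch of smooth periodic waves ends in a highest wave, which has a cusp
of exact H\"older exponent $1/2$. Truong, Wahl\'en and Wheeler \cite{TWW}
obtained the corresponding result for solitary waves.

For the Cauchy problem, the known criteria are conditions on the slope.
Seliger \cite{Seliger} argued formally, and Constantin and Escher \cite{CE}
proved, that breaking occurs when
\[
\inf_\R u_0'+\sup_\R u_0'\le-2K(0),
\]
provided that the kernel is continuous, integrable, even and decreasing on
$(0,\infty)$. See also the monograph of Naumkin and Shishmarev \cite{NS},
and the recent refinements by Lee \cite{Lee} and by Chen, Yang and Yin
\cite{CYY}. The kernel \eqref{eq:symbol} is unbounded, so this condition
does not apply to it. Hur \cite{Hur} proved breaking for \eqref{eq:W} under
hypotheses that include
\[
\varepsilon^2\Bigl(\inf_\R u_0'\Bigr)^2>1+\|u_0\|_{H^3}
\]
with a small $\varepsilon$. Saut and Wang \cite{SW} gave a simpler proof
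under conditions of a similar kind, and Oh and Pasqualotto \cite{OP}
constructed solutions that break along self-similar profiles of the Burgers
equation. Further results for perturbed Burgers equations are in
\cite{BNR,SW2}.

A different approach was taken by M\ae hlen and Xue \cite{MX}, for
equations with weaker dispersion than \eqref{eq:W}. They proved one-sided
H\"older estimates for entropy solutions, with constants depending on
$\|u_0\|_2$, and reversed time to bound the lifespan of classical
solutions with sufficiently skewed data.

\subsection{Main results}

Consider the data
\begin{equation}\label{eq:family}
u_0(x)=\lambda\,\phi(x/L),\qquad \lambda>0,\ L>0,
\end{equation}
with a fixed profile $\phi$. If the height $\lambda$ is fixed, however
large, and $L\to\infty$, then the slope tends to zero uniformly. As far as
we know, no earlier breaking criterion applies in this limit. It is not a
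perturbative one: dispersion is expected to act while the slope is still
small and to turn the front into a long train of oscillations, so that any
singularity has to form inside this train. The problem is therefore the
following.

\medskip
\noindent\textbf{Is there a height above which a wave governed by the
Whitham equation must break, no matter how long and gentle it is
initially?}
\medskip

Our first theorem gives a positive answer.

\begin{theorem}[Height criterion for breaking]\label{thm:height}
There is an absolute constant $A$ with the following property. Let
$u_0\in H^s(\R)$, $s>3/2$. If
\begin{equation}\label{eq:mean-height}
\Bigl|\int_\R u_0^3\dd x\Bigr|>A\int_\R u_0^2\dd x,
\end{equation}
then the solution of \eqref{eq:W} breaks, and $T^*\le3+18\|u_0\|_2^2$.
The solution also breaks if
\begin{equation}\label{eq:max-height}
\|u_0\|_\infty>A\log\bigl(1+\|u_0\|_2^{1/2}\bigr).
\end{equation}
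\end{theorem}

The quotient $\int u_0^3/\int u_0^2$ is the mean height of the wave with
respect to the weight $u_0^2$. For the data \eqref{eq:family} it is
proportional to $\lambda$ and independent of $L$.

The other two theorems need neither smoothness nor decay. A
\emph{continuous solution on $[0,T]$} is a bounded continuous function
$u$ on $[0,T]\times\R$ such that
\begin{equation}\label{eq:weak}
u_t+\bigl(\tfrac12u^2+K*u\bigr)_x=0
\quad\text{in }\mathcal D'((0,T)\times\R).
\end{equation}
It is \emph{global} if it is defined for $t\ge0$ and has these properties
for every $T$. This class contains strong solutions on the line and on any
circle, bores, and the cusped highest waves. We define the \emph{drop} of a
function $v$ at the point $x$ and the scale $h>0$ by
\begin{equation}\label{eq:drop}
D_hv(x)=\frac1h\int_{x-h}^xv(y)\dd y-\frac1h\int_x^{x+h}v(y)\dd y.
\end{equation}
We also write $\osc v=\sup v-\inf v$ and
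\begin{equation}\label{eq:gauges}
\begin{gathered}
\rho(h)=\min\{1,\sqrt h\},\qquad \ell(h)=\log(1+\sqrt h),\\
\Theta(h,M)=\rho(h)\left[1+\frac{\log(1+M/\rho(h))}{1+h}\right].
\end{gathered}
\end{equation}
Observe that $\Theta(h,M)\to1$ as $h\to\infty$, for every $M$.

\begin{theorem}[A drop criterion at every scale]\label{thm:drop}
There is an absolute constant $A$ with the following property. Let $u$ be
a continuous solution on $[0,T]$, and put $M=\osc u_0$. If
$D_hu_0(x_0)>A\,\Theta(h,M)$ for some $x_0\in\R$ and $h>0$, then
\begin{equation}\label{eq:lifespan}
T\le\frac{h}{D_hu_0(x_0)-A\,\Theta(h,M)}.
\end{equation}
Moreover, there is no global continuous solution in either of the
following cases.
\begin{enumerate}
\item[\textup{(i)}] The limits $u_0(\pm\infty)$ exist and
$u_0(-\infty)-u_0(+\infty)>A$.
\item[\textup{(ii)}] The datum has period $P$ and
$\osc u_0>A\log(1+\sqrt P)$.
\end{enumerate}
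\end{theorem}

\begin{theorem}[Universal bounds for unbroken solutions]\label{thm:universal}
There is an absolute constant $C$ such that every continuous solution on
$[0,T]$ satisfies
\begin{align}
|D_hu(t,x)|&\le C\left(\rho(h)+\frac{h}{\min\{t,T-t\}}\right),
\label{eq:univ-drop}\\
|u(t,x+h)-u(t,x)|&\le C\left(\ell(h)+\frac{h}{\min\{t,T-t\}}\right)
\label{eq:univ-mod}
\end{align}
for all $0<t<T$, $x\in\R$ and $h>0$.
\end{theorem}

\begin{remark}[Breaking as opposed to peaking]
The bound \eqref{eq:lifespan} holds for every bounded continuous weak
solution. Thus the solution cannot be continued beyond this time as a wave
with corners or cusps.
\end{remark}

\begin{remark}[Sharpness and limitations]
For every nonzero profile $\phi\in H^s(\R)$, the data \eqref{eq:family}
break once $\lambda$ exceeds a threshold independent of $L$, and
\eqref{eq:lifespan} gives the exact leading term of their lifespan as
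$\lambda\to\infty$. The exponent $1/2$ in $\rho$ is optimal. These facts
are proved in Proposition~\ref{prop:sharp}. Some positive threshold is
needed in Theorem~\ref{thm:height}, because smooth solitary waves exist.
We do not determine the best value of $A$, nor whether the logarithms can
be removed, and we do not prove that weak bores stay smooth.
\end{remark}

\begin{remark}[Other kernels]
The proofs of the three theorems use only that $K$ is even, that
$0\le\widehat K\le\widehat K(0)=1$, and the bounds \eqref{eq:K-bounds}
below. Hence they apply without change to the Fornberg--Whitham equation,
where $K(x)=\frac12e^{-|x|}$.
\end{remark}

\subsection{Motivation and strategy}

A related argument appears in the work of Luo, Ye and Yin \cite{LYY} on the
Degasperis--Procesi equation. They follow the spatial maximum
$\sup_x(-u_x-|u|)_+$. Their key step is to estimate the nonlocal term by
means of the slope constraint that this maximum itself provides, instead
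of a conserved norm. The result is a Riccati inequality that contains no
trace of the datum. All global solutions then obey one and the same
constraint, and this is shown to be incompatible with a property of the
datum that does not involve steepness.

Neither of the two ingredients of that argument is available for
\eqref{eq:W}. There is no transported momentum. There is also no common
bound for the slopes of global solutions, since smooth steady waves
approach a cusp. We therefore replace the slope by the drops
\eqref{eq:drop} at all scales. Put
\[
\Delta_h^2v(x)=v(x+h)+v(x-h)-2v(x).
\]
If $q'=u(t,q)$ and the scale shrinks according to $\eta'=-D_\eta u(t,q)$,
then \eqref{eq:drop-identity} below shows that $j=D_\eta u(t,q)/\eta$
satisfies
\[
j'\ge j^2+\eta^{-2}\Delta_\eta^2(K*u)(t,q).
\]
We use an integrated form of this Riccati inequality. Forward in time it
bounds drops, and backward in time it bounds rises.

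The role of the spatial maximum is taken by
\begin{equation}\label{eq:J}
J=\sup_{0<t<T}\ \sup_{x\in\R,\ h>0}
\frac{|u(t,x+h)-u(t,x)|}{\varepsilon+\sqrt h+h/\min\{t,T-t\}},
\qquad\varepsilon>0.
\end{equation}
We estimate the nonlocal term by the modulus of continuity that $J$
provides, and obtain
\[
J\le4+C\sqrt J.
\]
Hence $J$ is bounded by an absolute constant. This gives
\[
\|K*u(t)-u(t)\|_\infty\le C\qquad(1\le t\le T-1).
\]
In other words, the flux of an unbroken solution differs from the Burgers
flux $\frac12u^2+u$ by an absolute constant, however complicated its
oscillations are. An error of this size cannot prevent a large drop from
collapsing, which leads to Theorem~\ref{thm:drop}.

A wave of large mean height need not have a large drop at any single
scale. To prove Theorem~\ref{thm:height}, we show that an unbroken solution
has bounded mean oscillation on space-time parallelograms that move with
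the local mean velocity. A covering argument then produces a time at which
$\|u\|_3^3\le C\|u\|_2^2$, and the conservation laws contradict
\eqref{eq:mean-height}.

Several of the tools are classical. Balancing mass next to a
characteristic of a continuous solution is due to Dafermos \cite{Dafermos};
see also \cite{ABC}. Lemma~\ref{lem:drop-rise} is the usual semiconcavity
argument for Hamilton--Jacobi equations \cite{CS}, applied in both
directions of time. Estimates that improve themselves through the
smoothing of the kernel were used for steady waves in \cite{EW} and for
entropy solutions in \cite{MX}. The covering argument is modelled on that
of John and Nirenberg \cite{JN}.

\medskip
\noindent Three sections follow.

\noindent\textbf{Section~\ref{sec:prelim}.}
We record the local theory, the kernel estimates and the identities for
drops.

\noindent\textbf{Section~\ref{sec:drop}.}
We prove Theorems~\ref{thm:universal} and~\ref{thm:drop} and examine their
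sharpness.

\noindent\textbf{Section~\ref{sec:height}.}
We estimate the mean oscillation and deduce Theorem~\ref{thm:height}.

\section{Preliminaries}\label{sec:prelim}

The letters $C,C_0,C_1$ denote absolute constants, and $C$ may change from
line to line. Theorems~\ref{thm:height} and~\ref{thm:drop} remain true when
$A$ is increased, so each of their assertions may be proved with its own
constant.

\subsection{Local theory and conserved quantities}

The first lemma is the standard energy-method theory. See \cite{ABFS,EEP}
for well-posedness and \cite{KP} for the commutator estimate behind
\eqref{eq:Hs}. The operator $\mathcal L$ is skew-adjoint and does not
contribute to that estimate.

\begin{lemma}[Local theory]\label{lem:local}
Let $\mathcal L$ be the Fourier multiplier with symbol $i\xi m(\xi)$, where
$m$ is smooth, real, even and bounded. For $u_0\in H^s(\R)$, $s>3/2$, the
equation $u_t+uu_x+\mathcal Lu=0$ has a unique maximal solution in
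$C([0,T^*);H^s)\cap C^1([0,T^*);H^{s-1})$. It satisfies
\begin{equation}\label{eq:Hs}
\|u(t)\|_{H^s}\le\|u_0\|_{H^s}
\exp\left(c_s\int_0^t\|u_x(r)\|_\infty\dd r\right),
\end{equation}
where $c_s$ depends only on $s$. If $T^*<\infty$, then
$\int_0^{T^*}\|u_x(r)\|_\infty\dd r=\infty$.
\end{lemma}

\begin{lemma}[Conserved quantities]\label{lem:conserved}
A strong solution of \eqref{eq:W} satisfies
\begin{equation}\label{eq:conserved}
\|u(t)\|_2=\|u_0\|_2,\qquad
\Bigl|\int_\R u(t)^3\dd x-\int_\R u_0^3\dd x\Bigr|\le3\|u_0\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{eq:weak} by $u$ and by $\frac12u^2+K*u$, and integrate.
This shows that $\int u^2$ and $\int u^3+3\int u\,(K*u)$ are constant.
Since $0\le\widehat K\le1$, we have $0\le\int u\,(K*u)\le\|u_0\|_2^2$.
\end{proof}

\subsection{Kernel estimates}

By \cite[Section~2]{EW}, the function $K(x)-(2\pi|x|)^{-1/2}$ is smooth on
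$\R$, and $K$ and each of its derivatives are $O(e^{-a|x|})$ at infinity
for every $a<\pi/2$. In particular,
\begin{equation}\label{eq:K-bounds}
|K^{(n)}(x)|\le C|x|^{-\frac12-n}e^{-|x|/2}
\quad(x\ne0,\ n=0,1,2),\qquad \int_\R K\dd x=1.
\end{equation}

\begin{lemma}[The nonlocal term]\label{lem:kernel}
Let $v$ be bounded and continuous, and let $h>0$. Then
\begin{equation}\label{eq:K-first}
\|(K*v)(\cdot+h)-K*v\|_\infty\le C\sqrt h\,\|v\|_\infty.
\end{equation}
If $\alpha,\beta,\gamma\ge0$ and
$|v(x)-v(y)|\le\alpha+\beta|x-y|^{1/2}+\gamma|x-y|$ for all $x,y$, then
\begin{align}
\|\Delta_h^2(K*v)\|_\infty&\le C\sqrt h\,(\alpha+\beta\sqrt h+\gamma h),
\label{eq:K-second}\\
\|K*v-v\|_\infty&\le C(\alpha+\beta+\gamma).\label{eq:K-zero}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:K-bounds}, $\int_{-3h}^{3h}|K|\le C\sqrt h$. For $|z|>2h$, the
same bounds give
\[
|K(z+h)-K(z)|\le Ch|z|^{-3/2},\qquad
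|\Delta_h^2K(z)|\le Ch^2|z|^{-5/2}.
\]
Splitting the integrals at $|z|=2h$, we find
\[
\int_\R|K(z+h)-K(z)|\dd z\le C\sqrt h,\qquad
\int_\R|\Delta_h^2K(z)|\,|z|^\nu\dd z\le Ch^{\frac12+\nu}
\quad(0\le\nu\le1).
\]
The first inequality gives \eqref{eq:K-first}. The second gives
\eqref{eq:K-second}, because $\Delta_h^2K$ has integral zero and hence
\[
\Delta_h^2(K*v)(x)=\int_\R\Delta_h^2K(z)\,[v(x-z)-v(x)]\dd z.
\]
Finally, $(K*v-v)(x)=\int K(z)[v(x-z)-v(x)]\dd z$ and
$\int(1+|z|)|K(z)|\dd z<\infty$. This proves \eqref{eq:K-zero}.
\end{proof}

\subsection{Recovering a function from its drops}

\begin{lemma}[Dyadic identities]\label{lem:dyadic}
Let $v$ be continuous, $h>0$ and $h_n=2^{-n}h$. Then
\begin{equation}\label{eq:dyadic}
\begin{aligned}
v(x)-\frac1h\int_x^{x+h}v\dd y&=\frac12\sum_{n\ge1}D_{h_n}v(x+h_n),\\
\frac1h\int_{x-h}^xv\dd y-v(x)&=\frac12\sum_{n\ge1}D_{h_n}v(x-h_n).
\end{aligned}
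\end{equation}
Consequently,
\begin{equation}\label{eq:dyadic-increment}
\|D_hv\|_\infty\le\|v(\cdot+h)-v\|_\infty
\le\sum_{n\ge1}\|D_{h_n}v\|_\infty.
\end{equation}
\end{lemma}

\begin{proof}
The mean of $v$ over $[x,x+h_n]$ minus its mean over $[x,x+h_{n-1}]$ equals
$\frac12D_{h_n}v(x+h_n)$. The sum over $n$ telescopes, and the means tend
to $v(x)$. This is the first identity, and the second is obtained in the
same way. Adding the first identity at $x$ to the second at $x+h$ gives the
right inequality in \eqref{eq:dyadic-increment}. The left one follows from
$D_hv(x)=\frac1h\int_{x-h}^x[v(y)-v(y+h)]\dd y$.
\end{proof}

We shall need two elementary facts. First, separating the terms with
$h_n\le1$ from those with $h_n>1$ gives
\begin{equation}\label{eq:sums}
\sum_{n\ge1}\rho(h_n)\le C\ell(h),\qquad
\sum_{n\ge1}\frac{\rho(h_n)^{1/2}}{1+h_n}\le C\rho(h)^{1/2},\qquad
\rho(h)\le\frac{\ell(h)}{\log2}.
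\end{equation}
Second, for $a,\tau_0>0$ and $b\ge0$, the choice
$\tau=\min\{\tau_0,\sqrt{a/b}\}$ shows that
\begin{equation}\label{eq:optimize}
\min_{0<\tau\le\tau_0}\Bigl(\frac a\tau+b\tau\Bigr)
\le\frac{2a}{\tau_0}+2\sqrt{ab}.
\end{equation}

\subsection{Identities along characteristics}

Let $u$ be a continuous solution on $[0,T]$. The linear phase speed tends
to $0$ for short waves and to $1$ for long waves. Accordingly we split the
flux in two ways:
\begin{equation}\label{eq:f}
\tfrac12u^2+K*u=\tfrac12u^2+\sigma u+f_\sigma,\qquad
f_\sigma=K*u-\sigma u,\qquad\sigma\in\{0,1\}.
\end{equation}
A \emph{$\sigma$-characteristic} is a $C^1$ solution of
$q'(t)=\sigma+u(t,q(t))$. Since $u$ is bounded and continuous, Peano's
theorem provides one through each point, defined on all of $[0,T]$.
Uniqueness will not be needed.

\begin{lemma}[Mass next to a characteristic]\label{lem:mass}
Let $q$ be a $\sigma$-characteristic, let $U(t)=u(t,q(t))$, and let $\eta$
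be a real $C^1$ function on a subinterval of $[0,T]$. Then
\begin{equation}\label{eq:mass}
\begin{aligned}
\dt\int_q^{q+\eta}u(t,x)\dd x
&=U\eta'+\frac12(\eta')^2-\frac12\bigl(u(t,q+\eta)-U-\eta'\bigr)^2\\
&\quad-f_\sigma(t,q+\eta)+f_\sigma(t,q).
\end{aligned}
\end{equation}
If $\eta\ge0$, and $\eta D_\eta u$ is read as $0$ when $\eta=0$, then
\begin{equation}\label{eq:drop-identity}
\dt\bigl[\eta D_\eta u(t,q)\bigr]
=-(\eta')^2+\Delta_\eta^2f_\sigma(t,q)
+\frac12\sum_\pm\bigl(u(t,q\pm\eta)-U\mp\eta'\bigr)^2.
\end{equation}
\end{lemma}

\begin{proof}
The form $u\dd x-(\frac12u^2+K*u)\dd t$ has continuous coefficients and is
closed by \eqref{eq:weak}. It therefore has a primitive
$\Phi\in C^1([0,T]\times\R)$, so that
\[
\Phi_x=u,\qquad\Phi_t=-\tfrac12u^2-\sigma u-f_\sigma.
\]
Along any $C^1$ curve $X(t)$, the chain rule gives
\[
\dt\Phi(t,X)=\frac12(X'-\sigma)^2
-\frac12\bigl(X'-\sigma-u(t,X)\bigr)^2-f_\sigma(t,X).
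\]
Subtracting the case $X=q$ from the case $X=q+\eta$ yields \eqref{eq:mass}.
Since
\[
\int_q^{q+\eta}u\dd x+\int_q^{q-\eta}u\dd x=-\eta D_\eta u(t,q),
\]
the sum of \eqref{eq:mass} for $\eta$ and for $-\eta$ gives
\eqref{eq:drop-identity}.
\end{proof}

Define
\begin{equation}\label{eq:omega}
\omega_\sigma(t,h)=\sup_{0\le k\le h}\|\Delta_k^2f_\sigma(t)\|_\infty
\le4\|f_\sigma(t)\|_\infty.
\end{equation}
As a supremum of continuous functions of $t$, this is measurable in $t$.

\begin{lemma}[Drops and rises]\label{lem:drop-rise}
Let $\sigma\in\{0,1\}$, $t\in[0,T]$, $x\in\R$ and $h>0$. Then
\begin{align}
D_hu(t,x)&\le\frac h\tau+\frac1h\int_t^{t+\tau}\omega_\sigma(r,h)\dd r
&&(0<\tau\le T-t),\label{eq:forward}\\
-D_hu(t,x)&\le\frac h\tau+\frac1h\int_{t-\tau}^t\omega_\sigma(r,h)\dd r
&&(0<\tau\le t).\label{eq:backward}
\end{align}
\end{lemma}

\begin{proof}
Take a $\sigma$-characteristic with $q(t)=x$. Put
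$\eta(r)=h(1-|r-t|/\tau)$ and $G(r)=\eta D_\eta u(r,q(r))$, on
$[t,t+\tau]$ in the first case and on $[t-\tau,t]$ in the second. By
\eqref{eq:drop-identity},
\[
G'(r)\ge-\frac{h^2}{\tau^2}-\omega_\sigma(r,h).
\]
We have $G(t)=hD_hu(t,x)$, and $G$ vanishes at the other endpoint.
Integration gives both claims.
\end{proof}

\section{The universal bounds and the drop criterion}\label{sec:drop}

We begin with the estimate of the supremum $J$. It degenerates at the two
ends of the time interval, where we supplement it by a rough bound on the
amplitude. Together they give the drop criterion.

\subsection{The universal bounds}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Write $d(t)=\min\{t,T-t\}$. There are three steps.

\proofstep{Step 1. The nonlocal term is controlled by $J$.}
Fix $\varepsilon>0$ and define $J$ by \eqref{eq:J}. It is finite because
$u$ is bounded. Fix $t\in(0,T)$, and put
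\[
d=d(t),\qquad w(h)=\varepsilon+\sqrt h+h/d.
\]
If $|r-t|\le d/2$, then $d(r)\ge d/2$, and the definition of $J$ gives
\[
|u(r,x)-u(r,y)|\le2Jw(|x-y|)\qquad(x,y\in\R).
\]
By \eqref{eq:K-second}, whose right side increases with $h$,
\[
\omega_0(r,h)\le CJ\sqrt h\,w(h)\qquad(|r-t|\le d/2,\ h>0).
\]

\proofstep{Step 2. An absolute bound for $J$.}
Lemma~\ref{lem:drop-rise} with $\sigma=0$ now yields
\[
\|D_hu(t)\|_\infty\le\frac h\tau+CJ\tau\,\frac{w(h)}{\sqrt h}
\qquad(0<\tau\le d/2).
\]
By \eqref{eq:optimize},
\[
\|D_hu(t)\|_\infty\le\frac{4h}d+C\sqrt J\,h^{1/4}w(h)^{1/2}.
\]
Apply this at the scales $h_n=2^{-n}h$ and use $w(h_n)\le w(h)$. Then
\eqref{eq:dyadic-increment} gives
\[
|u(t,x+h)-u(t,x)|\le\frac{4h}d+C\sqrt J\,h^{1/4}w(h)^{1/2}
\le\bigl(4+C\sqrt J\bigr)w(h).
\]
Taking the supremum over $t$, $x$ and $h$, we obtain $J\le4+C\sqrt J$.
Hence $J$ is bounded by an absolute constant. Letting $\varepsilon\to0$,
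we arrive at
\begin{equation}\label{eq:holder}
|u(t,x+h)-u(t,x)|\le C\left(\sqrt h+\frac h{d(t)}\right)
\qquad(0<t<T,\ h>0).
\end{equation}
By \eqref{eq:K-zero}, this implies
\begin{equation}\label{eq:flux-defect}
\|f_1(t)\|_\infty\le C\left(1+\frac1{d(t)}\right).
\end{equation}

\proofstep{Step 3. Large scales.}
For $h\le1$, \eqref{eq:univ-drop} follows from \eqref{eq:holder} and
\eqref{eq:dyadic-increment}. For $h>1$, use Lemma~\ref{lem:drop-rise} with
$\sigma=1$ and $\tau=\min\{h,d/2\}$. By \eqref{eq:omega} and
\eqref{eq:flux-defect},
\[
\|D_hu(t)\|_\infty\le\frac h\tau+\frac{C\tau}h\Bigl(1+\frac1d\Bigr)
\le C+\frac{2h}d.
\]
This proves \eqref{eq:univ-drop}. Summing it by means of
\eqref{eq:dyadic-increment} and \eqref{eq:sums} gives \eqref{eq:univ-mod}.
\end{proof}

\subsection{An auxiliary bound on the amplitude}

\begin{lemma}\label{lem:amplitude}
A continuous solution on $[0,T]$ satisfies
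\begin{equation}\label{eq:amplitude}
\|u(t)\|_\infty\le2\|u_0\|_\infty+Ct,\qquad
\osc u(t)\le2\osc u_0+Ct\qquad(0\le t\le T).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t_1\in(0,T]$, let $N$ be the supremum of $|u|$ on $[0,t_1]\times\R$,
and let $0<t\le t_1$. Use \eqref{eq:mass} with $\sigma=0$ and the constant
$\eta=\pm h$, along a characteristic through $(t,x)$. Discarding the square
and using \eqref{eq:K-first}, we get
\[
\int_x^{x\pm h}u(t,y)\dd y\le h\|u_0\|_\infty+CtN\sqrt h.
\]
Since $x$ is arbitrary, the mean of $u(t)$ over any interval of length $h$
is at most $\|u_0\|_\infty+CtNh^{-1/2}$ in modulus.

Next, $\omega_0(r,k)\le CN\sqrt k$ for $r\le t_1$, by \eqref{eq:K-second}.
Hence \eqref{eq:backward} and \eqref{eq:optimize} give
\[
-D_ku(t,x)\le\frac{2k}t+C\sqrt N\,k^{1/4}\qquad(x\in\R,\ k>0).
\]
Inserted in the first identity of \eqref{eq:dyadic}, this bounds $u(t,x)$
from below. Inserted in the second, it bounds $u(t,x)$ from above. Thus
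\[
|u(t,x)|\le\|u_0\|_\infty
+C_1\left(\frac{tN}{\sqrt h}+\frac ht+\sqrt N\,h^{1/4}\right).
\]
Choose $h=(4C_1t)^2$. By Young's inequality the right side is at most
$\|u_0\|_\infty+\frac12N+Ct$. Taking the supremum over $t\le t_1$ and $x$
proves the first bound.

For any constant $c$, the function $u(t,x+ct)-c$ is again a continuous
solution. The second bound follows from the first on taking
$c=\frac12(\sup u_0+\inf u_0)$.
\end{proof}

By Lemmas~\ref{lem:local} and~\ref{lem:amplitude}, it suffices to show
$T^*<\infty$ in order to prove \eqref{eq:breaking}.

\subsection{The drop criterion}

\begin{proof}[Proof of Theorem~\ref{thm:drop}]
We may assume $M>0$. The first two steps prove that
\begin{equation}\label{eq:initial-drop}
D_hu_0(x)\le\frac hT+C\,\Theta(h,M)\qquad(x\in\R,\ h>0).
\end{equation}
In both we restrict $u$ to an interval $[0,\tau]$ with $\tau\le T$, and we
use \eqref{eq:holder} and \eqref{eq:flux-defect} with
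$d(r)=\min\{r,\tau-r\}$. For $a,b>0$, the inequality
$\min\{a,b/r\}\le2ab/(b+ar)$ gives
\begin{equation}\label{eq:log-integral}
\int_0^\tau\min\Bigl\{a,\frac b{d(r)}\Bigr\}\dd r
\le4b\log\Bigl(1+\frac{a\tau}b\Bigr).
\end{equation}

\proofstep{Step 1. The case $h\le1$.}
Take $\tau=\min\{T,\sqrt h\}$. By \eqref{eq:amplitude},
$\osc u(r)\le C(M+\sqrt h)$ on $[0,\tau]$. Apply \eqref{eq:K-second} once
with this bound and once with \eqref{eq:holder}. The smaller of the two
results gives
\[
\omega_0(r,h)\le C\sqrt h
\left(\sqrt h+\min\Bigl\{M,\frac h{d(r)}\Bigr\}\right).
\]
By \eqref{eq:forward} at $t=0$ and \eqref{eq:log-integral},
\[
D_hu_0(x)\le\frac h\tau+C\tau+C\sqrt h\log\Bigl(1+\frac{M\tau}h\Bigr)
\le\frac hT+C\sqrt h\left[1+\log\Bigl(1+\frac M{\sqrt h}\Bigr)\right].
\]
This is \eqref{eq:initial-drop} for $h\le1$.

\proofstep{Step 2. The case $h>1$.}
Take $\tau=\min\{T,h\}$. By \eqref{eq:amplitude} and \eqref{eq:K-zero},
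$\|f_1(r)\|_\infty\le C(M+h)$ on $[0,\tau]$. Together with
\eqref{eq:flux-defect}, this gives
\[
\omega_1(r,h)\le C\left(1+\min\Bigl\{M+h,\frac1{d(r)}\Bigr\}\right).
\]
Use \eqref{eq:forward} with $\sigma=1$, then \eqref{eq:log-integral}, and
finally $1+(M+h)h\le(1+M)(1+h)^2$. We obtain
\[
D_hu_0(x)\le\frac h\tau
+\frac Ch\Bigl[\tau+\log\bigl(1+(M+h)\tau\bigr)\Bigr]
\le\frac hT+C\left[1+\frac{\log(1+M)}h\right].
\]
This completes the proof of \eqref{eq:initial-drop}.

\proofstep{Step 3. The lifespan and bores.}
If $A$ is at least the constant in \eqref{eq:initial-drop}, rearranging
that inequality gives \eqref{eq:lifespan}. In case (i),
\[
D_hu_0(0)\to u_0(-\infty)-u_0(+\infty)>A,\qquad\Theta(h,M)\to1
\qquad(h\to\infty).
\]
So \eqref{eq:lifespan} applies with a large $h$ and excludes a global
solution.

\proofstep{Step 4. The oscillation of a global datum.}
Suppose that $u$ is global. Let $T\to\infty$ in \eqref{eq:initial-drop} and
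use $\log(1+z)\le\sqrt z$. This gives
\[
D_hu_0(x)\le C\rho(h)+C\sqrt M\,\frac{\rho(h)^{1/2}}{1+h}.
\]
For $R>0$ and $c\in\R$, put
\[
a(R,c)=\sup_{x\in\R}\Bigl|\frac1R\int_x^{x+R}u_0\dd y-c\Bigr|.
\]
At the scale $R$, the first identity in \eqref{eq:dyadic} bounds $u_0-c$
from above, and the second bounds it from below. By \eqref{eq:sums},
\[
M\le2a(R,c)+C\ell(R)+C\sqrt{M\ell(R)}.
\]
Young's inequality yields
\begin{equation}\label{eq:global-osc}
\osc u_0\le4a(R,c)+C\ell(R)\qquad(R>0,\ c\in\R).
\end{equation}
If $u_0$ has period $P$ and mean $c$, then $a(P,c)=0$. This proves (ii).
\end{proof}

\subsection{Sharpness of the exponent and of the lifespan}

\begin{proposition}[Sharpness]\label{prop:sharp}\mbox{}
\begin{enumerate}
\item[\textup{(i)}] Neither \eqref{eq:lifespan} nor \eqref{eq:univ-drop}
remains true if $\rho(h)$ is replaced by $\min\{1,h^\theta\}$ with
$\theta>1/2$.
\item[\textup{(ii)}] Let $\phi\in H^s(\R)\setminus\{0\}$, $s>3/2$, and put
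$\kappa=\max(-\phi')>0$. Let $T^*$ be the lifespan of the strong solution
with datum \eqref{eq:family}. Then
\[
\frac{\lambda T^*}L\longrightarrow\frac1\kappa
\qquad\text{as }\mu:=\frac\lambda{\rho(L)}\to\infty,
\]
uniformly in $L>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \cite{EW}, there is a continuous periodic travelling wave
$\varphi(x-ct)$ with $\varphi(0)-\varphi(x)\ge c_0|x|^{1/2}$ near $x=0$,
for some $c_0>0$. It is a global continuous solution. The first identity in
\eqref{eq:dyadic} at $x=0$ forces
\[
\limsup_{h\to0}\ h^{-1/2}\sup_xD_h\varphi(x)>0.
\]
Either modified statement would give
$\sup_xD_h\varphi(x)=O(h^\theta\log(1/h))$ on letting $T\to\infty$, with
$t=T/2$ in \eqref{eq:univ-drop}. This is a contradiction.

(ii) Choose $y_0$ with $\phi'(y_0)=-\kappa$, and let $0<k\le1$. Apply
\eqref{eq:initial-drop} with $x=Ly_0$ and $h=Lk$, and let $T\uparrow T^*$.
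Since $\rho(Lk)\le\rho(L)$ and $r\mapsto r\log(1+M/r)$ is increasing,
\[
\frac L{\lambda T^*}\ge\frac{D_k\phi(y_0)}k
-\frac{C\,[1+\log(1+\mu\osc\phi)]}{k\mu}.
\]
Let $\mu\to\infty$ and then $k\to0$. As $D_k\phi(y_0)/k\to\kappa$, we get
$\limsup\lambda T^*/L\le1/\kappa$, uniformly in $L$.

The opposite inequality is a standard stability argument. The function
$v(t,y)=\lambda^{-1}u(Lt/\lambda,Ly)$ solves $v_t+vv_y+\mathcal Lv=0$ with
$v(0)=\phi$, where $m(\xi)=\lambda^{-1}\widehat K(\xi/L)$ in the notation
of Lemma~\ref{lem:local}. By \eqref{eq:symbol},
\[
|\xi m(\xi)|\le\lambda^{-1}\min\{|\xi|,\sqrt{L|\xi|}\}
\le\mu^{-1}(1+\xi^2)^{1/2}.
\]
Fix $t_1<1/\kappa$. Let $V\in C([0,t_1];H^s)$ solve $V_t+VV_y=0$ with
$V(0)=\phi$, and let $B$ be the supremum of $|V_y|$ on $[0,t_1]\times\R$.
The difference $z=v-V$ satisfies
$z_t+zz_y+(Vz)_y+\mathcal Lz=-\mathcal LV$. Hence
\[
\dt\|z\|_2^2\le B\|z\|_2^2+2\mu^{-1}\|V\|_{H^1}\|z\|_2,
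\]
and $\|z\|_2=O(\mu^{-1})$ on the part of $[0,t_1]$ where $v$ exists. As
long as $\|v_y\|_\infty\le B+1$, \eqref{eq:Hs} bounds $\|z\|_{H^s}$
independently of $\lambda$ and $L$. Interpolation then gives
$\|z_y\|_\infty\le\frac12$ if $\mu$ is large. By continuity,
$\|v_y\|_\infty$ cannot reach $B+1$ before the time $t_1$, and
Lemma~\ref{lem:local} gives $\lambda T^*/L>t_1$.
\end{proof}

\section{The height criterion}\label{sec:height}

The estimate \eqref{eq:univ-drop} treats each scale separately. To bound a
cubic integral we must control all scales together. The required
information is contained in the squares in \eqref{eq:drop-identity}, which
have so far been discarded.

\subsection{Mean oscillation in space and time}

For $\lambda\in\R$, $r>0$ and $z_0=(t_0,x_0)$, define the parallelogram
\begin{equation}\label{eq:Q}
Q_\lambda(z_0,r)=\bigl\{(t,x):\ |t-t_0|<r,\
|x-x_0-(1+\lambda)(t-t_0)|<r\bigr\}.
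\end{equation}
Its area is $4r^2$. For fixed $\lambda$, these sets are the open balls of a
norm on $\R^2$.

\begin{lemma}[Oscillation on a moving parallelogram]\label{lem:bmo}
There is an absolute constant $C_0$ with the following property. Let $u$ be
a continuous solution on $[0,T]$, let $h>0$, and let $z_0=(t_0,x_0)$
satisfy $\min\{t_0,T-t_0\}\ge1+6h$. Put
\[
\lambda=\frac1h\int_{x_0}^{x_0+h}u(t_0,x)\dd x.
\]
Then
\begin{equation}\label{eq:bmo}
\iint_{Q_\lambda(z_0,5h)}(u-\lambda)^2\dd x\dd t\le C_0h^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $I=[t_0-5h,t_0+5h]$. On $I$ we have $\min\{t,T-t\}\ge1+h$. Hence
\eqref{eq:flux-defect} and \eqref{eq:univ-drop} give
\begin{equation}\label{eq:on-I}
\|f_1(t)\|_\infty\le C,\qquad
k\|D_ku(t)\|_\infty\le C\Bigl(h+\frac{k^2}h\Bigr)
\qquad(t\in I,\ k>0).
\end{equation}
Take a $1$-characteristic $q$ through $z_0$, and put
\[
U(t)=u(t,q(t)),\qquad W(t,k)=u(t,q(t)+k)-U(t).
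\]

\proofstep{Step 1. Increments from the characteristic.}
For the constant $\eta=k>0$, \eqref{eq:drop-identity} reads
\[
\frac12W(t,k)^2+\frac12W(t,-k)^2
=\dt\bigl[kD_ku(t,q)\bigr]-\Delta_k^2f_1(t,q).
\]
Integrating over $I$ and using \eqref{eq:on-I}, we obtain
\begin{equation}\label{eq:W-bound}
\int_IW(t,k)^2\dd t\le C\Bigl(h+\frac{k^2}h\Bigr)\qquad(k\in\R).
\end{equation}

\proofstep{Step 2. The speed of the characteristic.}
Let $a(t)=\frac1h\int_q^{q+h}u(t,x)\dd x$, so that $a(t_0)=\lambda$. By
\eqref{eq:mass} with $\eta=h$ and \eqref{eq:on-I},
\[
h|a'(t)|\le\tfrac12W(t,h)^2+C.
\]
Thus \eqref{eq:W-bound} gives $|a(t)-\lambda|\le C$ on $I$. By the
Cauchy--Schwarz inequality,
\[
|a(t)-U(t)|^2\le\frac1h\int_0^hW(t,k)^2\dd k.
\]
Using \eqref{eq:W-bound} once more, we conclude that
\begin{equation}\label{eq:U-bound}
\int_I|U(t)-\lambda|^2\dd t\le Ch.
\end{equation}

\proofstep{Step 3. Comparison with a straight line.}
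Since $q'=1+U$, \eqref{eq:U-bound} implies
\[
|q(t)-x_0-(1+\lambda)(t-t_0)|\le\int_I|U(r)-\lambda|\dd r\le C_1h
\qquad(t\in I).
\]
Every point of $Q_\lambda(z_0,5h)$ therefore has the form $(t,q(t)+k)$ with
$t\in I$ and $|k|\le(C_1+5)h$. By \eqref{eq:W-bound} and
\eqref{eq:U-bound},
\[
\iint_{Q_\lambda(z_0,5h)}(u-\lambda)^2\dd x\dd t
\le2\int_{|k|\le(C_1+5)h}\int_I
\bigl(W^2+|U-\lambda|^2\bigr)\dd t\dd k\le Ch^2.\qedhere
\]
\end{proof}

\subsection{Level sets of an unbroken solution}

\begin{lemma}[A cubic estimate]\label{lem:cubic}
Let $u$ be a strong solution of \eqref{eq:W}, and put $E=\|u_0\|_2^2$ and
$T_0=1+6E$. If $T^*>3T_0$, then
\begin{equation}\label{eq:cubic}
\frac1{T_0}\int_{T_0}^{2T_0}\int_\R|u|^3\dd x\dd t\le CE.
\end{equation}
\end{lemma}

\begin{proof}
We regard $u$ as a continuous solution on $[0,3T_0]$. Put
\[
S=(T_0,2T_0)\times\R,\qquad S'=(0,3T_0)\times\R,\qquad\Gamma=\sqrt{C_0},
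\]
and fix a level $\lambda\ge\Gamma+1$.

\proofstep{Step 1. Choice of a scale at each point.}
Let $z=(t,x)\in S$ satisfy $u(z)>\lambda$. The mean of $u(t)$ over
$[x,x+h]$ is continuous in $h$ and tends to $u(z)$ as $h\to0$. By
\eqref{eq:conserved}, it is at most $\sqrt{E/h}$. Hence it equals $\lambda$
for some $h=h_z$ with
\[
0<h_z\le E/\lambda^2\le E.
\]
Since $\min\{t,3T_0-t\}\ge T_0\ge1+6h_z$, Lemma~\ref{lem:bmo} applies to
$z$ and $h_z$.

\proofstep{Step 2. Covering.}
The parallelograms $Q_\lambda(z,h_z)$ all have the same parameter
$\lambda$. They are therefore balls for one norm, and their radii are
bounded. Vitali's covering lemma gives a countable disjoint subfamily
$Q_i=Q_\lambda(z_i,h_i)\subset S'$ such that the sets $Q_\lambda(z_i,5h_i)$
cover $S\cap\{u>\lambda\}$. By \eqref{eq:bmo},
\[
\iint_S(u-\lambda)_+^2\dd x\dd t\le C_0\sum_ih_i^2.
\]
On the other hand, \eqref{eq:bmo} and Chebyshev's inequality give
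\[
|Q_i\cap\{u\le\lambda-\Gamma\}|\le C_0h_i^2/\Gamma^2=h_i^2.
\]
As $|Q_i|=4h_i^2$, we have $h_i^2\le|Q_i\cap\{u>\lambda-\Gamma\}|$. The
$Q_i$ are disjoint, so
\[
\iint_S(u-\lambda)_+^2\dd x\dd t\le C_0\,|S'\cap\{u>\lambda-\Gamma\}|.
\]
Lemma~\ref{lem:bmo} holds for means of either sign. The same argument with
the parallelograms $Q_{-\lambda}$ thus gives this inequality with $-u$ in
place of $u$. Adding the two, we find
\begin{equation}\label{eq:level}
\iint_S(|u|-\lambda)_+^2\dd x\dd t
\le C_0\,|S'\cap\{|u|>\lambda-\Gamma\}|\qquad(\lambda\ge\Gamma+1).
\end{equation}

\proofstep{Step 3. Integration over the levels.}
Integrate \eqref{eq:level} over $\lambda\in(\Gamma+1,\infty)$. Since
$(|u|-1)_+\le u^2$,
\[
\frac13\iint_S(|u|-\Gamma-1)_+^3\dd x\dd t
\le C_0\iint_{S'}(|u|-1)_+\dd x\dd t\le3C_0T_0E.
\]
Now \eqref{eq:cubic} follows from the pointwise inequality
\[
|u|^3\le2(\Gamma+1)u^2+8(|u|-\Gamma-1)_+^3.\qedhere
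\]
\end{proof}

\subsection{Breaking of high waves}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Suppose first that $T^*>3+18\|u_0\|_2^2$. By Lemma~\ref{lem:cubic}, there
is a time $t$ at which $\|u(t)\|_3^3\le C\|u_0\|_2^2$. Then
\eqref{eq:conserved} gives
\[
\Bigl|\int_\R u_0^3\dd x\Bigr|\le(C+3)\|u_0\|_2^2.
\]
If $A\ge C+3$, this contradicts \eqref{eq:mean-height}. Hence
\eqref{eq:mean-height} implies $T^*\le3+18\|u_0\|_2^2$.

Next suppose that $T^*=\infty$ and $b:=\|u_0\|_2>0$. Apply
\eqref{eq:global-osc} with $c=0$ and $R=\max\{b,b^2\}$. By the
Cauchy--Schwarz inequality and \eqref{eq:sums},
\[
a(R,0)\le\frac b{\sqrt R}=\rho(b)\le\frac{\ell(b)}{\log2},\qquad
\ell(R)\le2\ell(b).
\]
Since $u_0$ vanishes at infinity,
\[
\|u_0\|_\infty\le\osc u_0\le C\log\bigl(1+\|u_0\|_2^{1/2}\bigr).
\]
For large $A$ this contradicts \eqref{eq:max-height}.

Thus either hypothesis gives $T^*<\infty$. The solution stays bounded by
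Lemma~\ref{lem:amplitude}, and its slope is unbounded by
Lemma~\ref{lem:local}. This is \eqref{eq:breaking}.
\end{proof}

\end{document}
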